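# The group factor of a hyperbolic manifold determines its dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that two real hyperbolic manifolds of finite volume have the same dimension if the von Neumann algebras of their fundamental groups are isomorphic, even up to amplification. The same holds for complex hyperbolic manifolds. The proof rests on a local rigidity theorem, obtained from the spectral analysis of a Laplace operator that couples two representations of the group. In real dimension at least four and complex dimension at least two, it also shows that these factors have countable fundamental group.

1. Introduction.
2. Lattices in hyperbolic spaces.
3. Tempered representations and their cohomology.
4. Spectral analysis of a Laplace operator.
5. Non-isomorphism of the factors.
6. Automorphisms and fundamental group.
7. The limit cases.

Appendix. References.

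## 1. Introduction

A countable group $\Gamma$ whose non-trivial conjugacy classes are infinite (an ICC group) generates a II$_1$ factor $L\Gamma$. When $\Gamma$ is a lattice in a simple Lie group, a basic question is how much of the Lie group can be recovered from this factor. Cowling and Haagerup [9] showed that for lattices in $Sp(n,1)$ the factor determines $n$. Their invariant equals $1$ for all lattices in $SO(n,1)$ and $SU(n,1)$, so it leaves the question open for these two families.

Later work found further properties that these factors have in common. They are all strongly solid, by Sinclair [26]. Except in the case of the hyperbolic plane they are all strongly 1-bounded, by Shlyakhtenko [25], which separates them from the factors of free groups and surface groups. To our knowledge, no two lattices in the groups $SO(n,1)$, $n\ge3$, and $SU(n,1)$, $n\ge2$, were known to have non-isomorphic factors. Two announcements of 2026 lie on either side of the question. The free group factors are all isomorphic [18], whereas factors of lattices with property (T) are very rigid; see the account in [7]. Hyperbolic lattices do not have property (T).

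We settle the question by showing that the factor determines the volume growth exponent of the hyperbolic space,
$$
Q(H^n_{\mathbb R})=n-1,\qquad Q(H^n_{\mathbb C})=2n\qquad(n\ge2).\tag{1.1}
$$
More precisely, let $\Gamma$ and $\Lambda$ be the fundamental groups of complete manifolds of finite volume covered by hyperbolic spaces $X$ and $X'$. Then
$$
L\Gamma\ \text{is isomorphic to an amplification of}\ L\Lambda\quad\Longrightarrow\quad Q(X)=Q(X').\tag{1.2}
$$
Thus the factor determines the dimension within each of the two families. Theorem 5.3 also covers lattices with torsion.

The scheme of the proof loosely resembles that of Floris and Koelink [14]. To obtain a scalar identity from an addition formula in non-commuting variables, they apply a tensor product of two $*$-representations, diagonalise a self-adjoint operator $TT^*$, and take matrix elements against its eigenvectors. Our treatment of the relations of $\Gamma$ has a similar outline. Two nearby copies of $\Gamma$ in a finite von Neumann algebra act on one Hilbert space, one from the left and one from the right. We analyse an operator $\sum T_s^*T_s$ on this space. Matrix elements against its lowest eigenvector reduce the comparison of the two copies to a scalar homomorphism, and this forces them to be conjugate up to a character. No $q$-special functions occur.

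The main difficulty is that the two copies are close only in $L^2$-norm, so they may differ completely on a small projection. Vectors concentrated on such projections are controlled by a non-commutative form of Herz's majorisation principle [16]; see Proposition 4.2.

Several other ingredients are known. The exponent $Q$ governs first cohomology in the work of Pansu [19] and Shalom [24], and Proposition 3.4 is a variant of their vanishing theorems. Rescaling and passing to an ultraproduct is a standard route to local rigidity; see Fisher and Margulis [13]. The splitting of the ultraproduct is of Kadec–Pełczyński type; cf. Raynaud and Xu [23]. We play rigidity against a deformation as in Popa's theory [22] and Peterson's $L^2$-rigidity [20], using the Gaussian deformation of [21], [26]. Norms of left–right multiplication operators were used in [2], [5] to distinguish $q$-Gaussian algebras in infinitely many variables; see also [11].

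Section 2 collects facts on hyperbolic lattices. Section 3 introduces a class of representations with vanishing first cohomology. Section 4 contains the spectral analysis and the local rigidity theorem. We apply it to the isomorphism problem in section 5 and to automorphisms in section 6. Section 7 treats the three-dimensional case and the limits of the method. Some estimates are postponed to the Appendix.

We write $p'$ for the exponent conjugate to $p$ and $\widehat\Gamma$ for the compact group $\mathrm{Hom}(\Gamma,\mathbb T)$. Inner products are linear in the first variable. Two II$_1$ factors are *stably isomorphic* if one is isomorphic to an amplification of the other.

## 2. Lattices in hyperbolic spaces

In this section we fix the geometric notation and state two results from the literature.

For $\mathbb F=\mathbb R$ or $\mathbb C$ and $n\ge2$ we realise $X=H^n_{\mathbb F}$ as the open unit ball of $\mathbb F^n$, with origin $o$ and distance
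$$
\cosh d(x,y)=\frac{|1-\langle x,y\rangle|}{(1-|x|^2)^{1/2}(1-|y|^2)^{1/2}}.\tag{2.1}
$$
For $t\ge1$, the ball of radius $t$ and the shell between radii $t$ and $t+1$ both have volume comparable to $e^{Qt}$, where $Q=Q(X)$ is given by (1.1).

The identity component $G$ of $\mathrm{Isom}(X)$ has finite index and is a simple Lie group with trivial centre. Put $|g|=d(o,go)$. Its Lie algebra $\mathfrak g$ contains an element $H$ such that $a_t=\exp tH$ satisfies $|a_t|=|t|$, and $\mathfrak g$ is the sum of the eigenspaces $\mathfrak g_j$ of $\operatorname{ad}H$ for $j=0,\pm1,\pm2$. Moreover $\mathfrak g_{\pm2}=[\mathfrak g_{\pm1},\mathfrak g_{\pm1}]$. The subalgebra generated by $\mathfrak g_1$ and $\mathfrak g_{-1}$ is therefore an ideal, so it is all of $\mathfrak g$.

**Lemma 2.1.** *For $\varphi,\psi\in C_c(G)$ there is a constant $C$ such that, for all $h\in G$ and $1\le p<\infty$,*
$$
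\|\psi*\delta_h*\varphi\|_{p'}\le Ce^{-Q|h|/p}.
$$

The proof is in the Appendix. We also need the Kunze–Stein phenomenon.

**Theorem 2.2** (Cowling [8]). *For $1\le a<b\le2$ there is a constant $C$ such that $\|f*h\|_b\le C\|f\|_a\|h\|_b$ for all $f,h\in C_c(G)$.*

The usual statement is the case $b=2$. The other cases follow by bilinear interpolation with $L^1*L^1\subset L^1$.

Every lattice $\Gamma$ in $\mathrm{Isom}(X)$ is finitely presented and ICC. We put $\Gamma_0=\Gamma\cap G$. By a *reflection* we mean an isometry of $H^n_{\mathbb R}$ whose fixed set is a hyperplane. Torsion-free lattices and lattices contained in $G$ have no reflections.

Let $D\subset G$ be a Borel fundamental domain for $G/\Gamma_0$. For $g\in G$ and $x\in D$ write $gx=(g\cdot x)\alpha(g,x)$, with $g\cdot x\in D$ and $\alpha(g,x)\in\Gamma_0$. Let $\ell$ be a word length on $\Gamma_0$.

**Theorem 2.3** (Shalom [24, §3]). *If $Q>2$, that is, if $X$ is neither $H^2_{\mathbb R}$ nor $H^3_{\mathbb R}$, then $D$ can be chosen so that $\int_D\ell(\alpha(g,x))^2\,dx<\infty$ for every $g\in G$.*

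For cocompact lattices any relatively compact $D$ will do.

## 3. Tempered representations and their cohomology

Throughout this section and the next, $\Gamma$ is a lattice in $\mathrm{Isom}(X)$ and
$$
2<p<Q.
$$
We isolate a decay condition on unitary representations of $\Gamma$ that survives ultraproducts and forces the first cohomology to vanish.

For a unitary representation $\pi$ of $\Gamma$ on $\mathcal H$, let $\operatorname{Ind}\pi$ be the representation of $G$ induced from $\pi|_{\Gamma_0}$. It acts on $L^2(D,\mathcal H)$ by
$$
(\operatorname{Ind}\pi(g)F)(x)=\pi(\alpha(g^{-1},x))^{-1}F(g^{-1}\cdot x).\tag{3.1}
$$

**Definition 3.1.** We call $\pi$ *$p$-tempered* if there is a constant $C$ such that
$$
\|\operatorname{Ind}(\chi\otimes\pi)(f)\|\le C\|f\|_{p'}\qquad\text{for all } f\in C_c(G),\ \chi\in\widehat\Gamma.\tag{3.2}
$$

This class is closed under finite direct sums and under twisting by characters. It is also closed under weak containment, since induction preserves weak containment [1, Appendix F]. In particular, if $\bigoplus_k\pi_k$ is $p$-tempered, then so is every ultraproduct of the $\pi_k$.

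We say that $\pi$ is *majorised* by $\sigma$ if there is a map $m:\mathcal H_\pi\to\mathcal H_\sigma$, not necessarily linear, with $\|m(\xi)\|=\|\xi\|$ and
$$
|\langle\pi(\gamma)\xi,\eta\rangle|\le\langle\sigma(\gamma)m(\xi),m(\eta)\rangle\qquad(\gamma\in\Gamma,\ \xi,\eta\in\mathcal H_\pi).\tag{3.3}
$$

**Lemma 3.2.** *If $\pi$ is majorised by $\sigma$, then $\|\operatorname{Ind}(\chi\otimes\pi)(f)\|\le\|\operatorname{Ind}\sigma(|f|)\|$. Hence $\pi$ is $p$-tempered whenever $\sigma$ is.*

*Proof.* Let $F_1,F_2\in L^2(D,\mathcal H_\pi)$ be simple functions. Then $m\circ F_i$ is simple and has the same norm as $F_i$. By (3.1) and (3.3),
$$
|\langle\operatorname{Ind}(\chi\otimes\pi)(g)F_1,F_2\rangle|\le\langle\operatorname{Ind}\sigma(g)\,m\circ F_1,\,m\circ F_2\rangle .
$$
Integrate against $|f|$ and use that simple functions are dense. $\square$

A unitary representation of a locally compact group is an *$L^r$-representation* if there is a dense subspace all of whose matrix elements lie in $L^r$. It is then also an $L^{r_1}$-representation for every $r_1>r$.

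**Lemma 3.3.**

1. *Every $L^r$-representation of $\Gamma$ with $2\le r<p$ is $p$-tempered.*
2. *If $\Gamma$ contains no reflections and $p>Q/2$, then the conjugation representation on $\ell^2(\Gamma\setminus\{1\})$ is $p$-tempered.*

*Proof.* We first show, by the argument of [10], that every $L^r$-representation $\Pi$ of $G$ with $2\le r<p$ satisfies
$$
\|\Pi(f)\|\le C\|f\|_{p'},\tag{3.4}
$$
where $C$ is the constant of Theorem 2.2 for $a=p'$ and $b=r'$. Put $h=f^**f$. For $\xi$ in the dense subspace, Hölder's inequality and Theorem 2.2 give
$$
\langle\Pi(h)^j\xi,\xi\rangle\le C_\xi\|h^{*j}\|_{r'}\le C_\xi\,(C\|f\|_{p'})^{2j-1}\|f\|_{r'} .
$$
So the spectral measure of $\Pi(h)$ at $\xi$ is supported in $[0,C^2\|f\|_{p'}^2]$. Since these $\xi$ are dense, (3.4) follows.

If $\pi$ is an $L^r$-representation of $\Gamma$, then so is $\chi\otimes\pi$, and the induced representation is an $L^r$-representation of $G$ (see the Appendix). This proves 1.

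For 2, the conjugation representation is majorised by itself through $m(\xi)=|\xi|$, so by Lemma 3.2 we need only consider $\chi=1$. The induced representation is a direct sum of representations $L^2(G/Z)$, where $Z$ is the centraliser in $\Gamma_0$ of some $\gamma\in\Gamma\setminus\{1\}$. Fix $r$ with $\max(2,Q/2)<r<p$.

If $\gamma$ has no fixed point in $X$, then $Z$ preserves a set of one or two boundary points and is amenable. In this case $L^2(G/Z)$ is weakly contained in the $L^r$-representation $L^2(G)$. If $\gamma$ has a fixed point, then $L^2(G/Z)$ is itself an $L^r$-representation (see the Appendix). In both cases (3.4) holds with the same constant. $\square$

**Proposition 3.4.** *A $p$-tempered representation $\pi$ of $\Gamma$ has no non-zero invariant vector, and $H^1(\Gamma,\pi)=0$.*

*Proof.* Put $\Pi=\operatorname{Ind}\pi$. An invariant vector for $\pi$ gives one for $\Pi$, and then $|\int f|\le C\|f\|_{p'}$ for all $f\in C_c(G)$. This is impossible, because $G$ has infinite volume and $p'>1$.

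Now let $c$ be a cocycle for $\pi$. We must find a fixed point for the affine action $\gamma\cdot\xi=\pi(\gamma)\xi+c(\gamma)$. We may assume that $\mathcal H$ is separable. A fixed point for $\Gamma_0$ suffices, since the centroid of its finite $\Gamma$-orbit is fixed by $\Gamma$.

In (3.1), replace $\pi$ by this affine action. By Theorem 2.3 the resulting formula defines an affine isometric action of $G$ on $L^2(D,\mathcal H)$ with linear part $\Pi$. It is measurable, hence continuous. A fixed point of $G$ corresponds to an equivariant map $G\to\mathcal H$ that is almost everywhere constant, and its value is fixed by $\Gamma_0$. So it remains to find a fixed point of $G$.

Let $\eta\in C_c^\infty(G)$ be a probability density, and put
$$
\xi_0=\int\eta(g)\,g\cdot0\,dg,\qquad \xi_1=\int\eta(g)\,g\cdot\xi_0\,dg,\qquad F(g)=g\cdot\xi_1 .
$$
The orbit maps of $\xi_0$ and $\xi_1$ are smooth. Let $w(Y)$ be the derivative of $\exp(sY)\cdot\xi_0$ at $s=0$. We regard $Y\in\mathfrak g$ as a left invariant vector field. If $Y_j$ is a basis of $\mathfrak g$, then
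$$
(YF)(g)=\Pi(g)\int\eta(h)\Pi(h)\,w(\operatorname{Ad}(h^{-1})Y)\,dh=\Pi(g)\sum_j\Pi(\eta_{Y,j})\,w(Y_j)
$$
for suitable $\eta_{Y,j}\in C_c(G)$. By (3.2) and Lemma 2.1 we obtain, for $\varphi\in C_c(G)$ and $t\ge0$,
$$
\Big\|\int\varphi(g)(YF)(ga_t)\,dg\Big\|=\Big\|\sum_j\Pi(\varphi*\delta_{a_t}*\eta_{Y,j})\,w(Y_j)\Big\|\le C_{\varphi,Y}\,e^{-Qt/p}.\tag{3.5}
$$

Define $\zeta_t=\int\eta(g)F(ga_t)\,dg$. By (3.5) with $Y=H$, the derivative of $\zeta_t$ is integrable on $[0,\infty)$. So $\zeta_t$ has a limit $\zeta$ as $t\to\infty$.

For $g_0\in G$ we have
$$
g_0\cdot\zeta_t-\zeta_t=\int\psi(g)F(ga_t)\,dg,\qquad\psi(g)=\eta(g_0^{-1}g)-\eta(g).
$$
The function $\psi$ has integral zero and $G$ is connected, so $\psi$ is the divergence of a smooth compactly supported vector field. As $G$ is unimodular, this means that $\psi=\sum_jY_j\psi_j$ with $\psi_j\in C_c^\infty(G)$. Each $Y_j$ is a linear combination of iterated brackets of elements of $\mathfrak g_{\pm1}$. Hence $\psi$ is a finite sum of functions $Y\varphi$ with $Y\in\mathfrak g_{\pm1}$ and $\varphi\in C_c^\infty(G)$.

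For such $Y$ we have $\exp(sY)a_t=a_t\exp(se^{\mp t}Y)$, and integration by parts gives
$$
\int(Y\varphi)(g)F(ga_t)\,dg=-e^{\mp t}\int\varphi(g)(YF)(ga_t)\,dg .
$$
By (3.5) this is $O(e^{(1-Q/p)t})$, which tends to zero since $p<Q$. Therefore $g_0\cdot\zeta=\zeta$. $\square$

## 4. Spectral analysis of a Laplace operator

In this section we compare two nearby copies of $\Gamma$ in a von Neumann algebra $N$ with a faithful normal finite trace $\tau$.

By a *representation of $\Gamma$ in $N$* we mean a homomorphism $u$ from $\Gamma$ to the unitary group of $eNe$, where $e=u_1$ is a non-zero projection, called the support. We write $\sigma_u$ for the representation $x\mapsto u_\gamma xu_\gamma^*$ on $L^2(eNe)\ominus\mathbb Ce$.

Let $u,u^1,u^2,\dots$ be representations in $N$ with supports $e,e_1,e_2,\dots$, and normalise $\tau(e)=1$. We assume that
$$
\lim_{k\to\infty}\|u^k_\gamma-u_\gamma\|_2=0\quad(\gamma\in\Gamma),\qquad\sigma_u\oplus\bigoplus_k\sigma_{u^k}\ \text{ is $p$-tempered}.\tag{4.1}
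$$
In particular $\|e_k-e\|_2\to0$. The left action of $u^k$ and the right action of $u$ combine to a unitary representation
$$
\pi_k(\gamma)\xi=u^k_\gamma\,\xi\,u_\gamma^*\qquad\text{on }\ \mathcal H_k=e_kL^2(N)e .\tag{4.2}
$$
Its matrix elements are estimated by the following inequality.

**Lemma 4.1.** *For $a,b\in N$ and $x,y\in L^2(N)$,*
$$
|\langle axb^*,y\rangle|\le\langle a|x^*|a^*,|y^*|\rangle^{1/2}\,\langle b|x|b^*,|y|\rangle^{1/2}.
$$

*Proof.* Write $x=|x^*|^{1/2}v|x|^{1/2}$ and $y=|y^*|^{1/2}w|y|^{1/2}$, with partial isometries $v,w$. Then
$$
\langle axb^*,y\rangle=\tau(w^*AvB),\qquad A=|y^*|^{1/2}a|x^*|^{1/2},\quad B=|x|^{1/2}b^*|y|^{1/2}.
$$
The modulus of this is at most $\|A\|_2\|B\|_2$, and these norms are the two factors in the statement. $\square$

For a free ultrafilter $\omega$ on $\mathbb N$, let $\pi_\omega$ be the ultraproduct of the $\pi_k$, acting on the Hilbert space ultraproduct $\mathcal H_\omega$. The sequence $(e_ke)$ defines a unit vector $\Omega\in\mathcal H_\omega$.

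**Proposition 4.2.** *The vector $\Omega$ is invariant, and the restriction of $\pi_\omega$ to $\Omega^\perp$ is $p$-tempered.*

*Proof.* Let $\mathcal K\subset\mathcal H_\omega$ be the closure of the set of classes of sequences $x_k\in e_kNe$ that are bounded in operator norm. It is an invariant subspace containing $\Omega$. For such a sequence, (4.1) gives
$$
\|x_k-ex_k\|_2\to0,\qquad\|\pi_k(\gamma)x_k-u_\gamma(ex_k)u_\gamma^*\|_2\to0 .
$$
So $(x_k)\mapsto(ex_k)$ extends to an isometric intertwiner from $\mathcal K$ into the ultrapower of the conjugation representation on $L^2(eNe)$. It sends $\Omega$ to $e$. Hence $\Omega$ is invariant, and $\mathcal K\ominus\mathbb C\Omega$ embeds in an ultrapower of $\sigma_u$ and is $p$-tempered.

For each $\xi\in\mathcal K^\perp$ fix a representing sequence $(\xi_k)$, with polar decompositions $\xi_k=z_k|\xi_k|$. The partial isometries $z_k$ lie in $e_kNe$ and define a vector of $\mathcal K$. Therefore
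$$
\lim_\omega\tau(|\xi_k^*|)=\lim_\omega\tau(|\xi_k|)=\lim_\omega\langle\xi_k,z_k\rangle=0 .
$$
Thus $|\xi_k^*|\in L^2(e_kNe_k)$ and $|\xi_k|\in L^2(eNe)$ are asymptotically orthogonal to $e_k$ and $e$ respectively. It follows that
$$
m(\xi)=2^{-1/2}\big((|\xi_k^*|),(|\xi_k|)\big)
$$
is a vector of norm $\|\xi\|$ in the space of $\sigma=\prod_\omega\sigma_{u^k}\oplus\prod_\omega\sigma_u$.

Apply Lemma 4.1 with $a=u^k_\gamma$ and $b=u_\gamma$, and bound the geometric mean by the arithmetic mean. In the limit this gives (3.3) for all $\xi,\eta\in\mathcal K^\perp$. So $\pi_\omega|_{\mathcal K^\perp}$ is majorised by $\sigma$. Since $\sigma$ is $p$-tempered by (4.1), Lemma 3.2 completes the proof. $\square$

Propositions 3.4 and 4.2 have two consequences. No non-zero vector of $\Omega^\perp$ transforms under $\pi_\omega$ by a character, and every cocycle with values in $\Omega^\perp$ is a coboundary.

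Fix a finite generating set $S$ of $\Gamma$. For $\chi\in\widehat\Gamma$ consider the positive operator
$$
\Delta_{k,\chi}=\sum_{s\in S}T_s^*T_s,\qquad T_s=\overline{\chi(s)}\,\pi_k(s)-1,\tag{4.3}
$$
on $\mathcal H_k$. The bottom of its spectrum depends continuously on $\chi$. Let $\lambda_k$ be its minimum over $\widehat\Gamma$, attained at $\chi_k$. Testing $\Delta_{k,1}$ on $e_ke$ shows that $\lambda_k\to0$.

**Lemma 4.3.** *For large $k$ the number $\lambda_k$ is an eigenvalue of $\Delta_{k,\chi_k}$. Moreover $\chi_k\to1$, and there are unit eigenvectors $v_k$ with $\|v_k-e\|_2\to0$.*

*Proof.* We claim that there is $\kappa>0$ such that
$$
\langle\Delta_{k,\chi}\xi,\xi\rangle\ge\kappa\|\xi\|^2
$$
for all large $k$, all $\chi$ and all $\xi\perp e_ke$. Otherwise, along a subsequence, there are characters and unit vectors $\xi_k\perp e_ke$ for which the left-hand side tends to zero. For $\omega$ containing this subsequence, $(\xi_k)$ is a unit vector of $\Omega^\perp$ that transforms by the limit character. This is impossible.

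By the claim, the spectral projection of $\Delta_{k,\chi_k}$ for $[0,\kappa)$ has rank at most one. So $\lambda_k$ is an eigenvalue once $\lambda_k<\kappa$. Choose a unit eigenvector $v_k$ with $\langle v_k,e_ke\rangle\ge0$.

For any $\omega$, the vector $v=(v_k)$ transforms by $\lim_\omega\chi_k$, and so does its component in $\Omega^\perp$. That component therefore vanishes. Hence $v=\Omega$ and $\lim_\omega\chi_k=1$. Since $\omega$ was arbitrary, the lemma follows. $\square$

We can now prove the local rigidity theorem.

**Theorem 4.4.** *Assume (4.1). Then for all large $k$ there are $\chi_k\in\widehat\Gamma$ and partial isometries $v_k\in N$ such that*
$$
v_k^*v_k=e,\qquad v_kv_k^*=e_k,\qquad u^k_\gamma=\chi_k(\gamma)\,v_ku_\gamma v_k^*\quad(\gamma\in\Gamma).
$$
*Moreover $\chi_k\to1$ and $\|v_k-e\|_2\to0$.*

*Proof.* Take $\chi_k$ and $v_k$ from Lemma 4.3, and put $\rho_k=\overline{\chi_k}\otimes\pi_k$. We first show that $\lambda_k=0$ for all large $k$.

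Suppose not, and choose $\omega$ containing the set of $k$ with $\lambda_k>0$. For these $k$ put
$$
\varepsilon_k=\lambda_k^{1/2},\qquad c_k(\gamma)=\varepsilon_k^{-1}\big(\rho_k(\gamma)v_k-v_k\big).
$$
These are cocycles with $\sum_{s\in S}\|c_k(s)\|^2=1$. Since $\chi_k\to1$, they define a cocycle $c$ for $\pi_\omega$. Its component in $\Omega^\perp$ is a coboundary, so
$$
c(\gamma)=\phi(\gamma)\Omega+\pi_\omega(\gamma)\xi-\xi\tag{4.4}
$$
for some $\xi=(\xi_k)\in\Omega^\perp$ and some homomorphism $\phi:\Gamma\to\mathbb C$. The scalar $\phi(\gamma)$ is the limit of the matrix elements $\langle c_k(\gamma),v_k\rangle$, and
$$
\operatorname{Re}\langle c_k(\gamma),v_k\rangle=-\tfrac12\varepsilon_k\|c_k(\gamma)\|^2\longrightarrow0 .
$$
Thus $\phi=i\theta$ for a real homomorphism $\theta$.

Put $\chi_k'=\chi_ke^{i\varepsilon_k\theta}$ and $v_k'=v_k-\varepsilon_k\xi_k$. Then
$$
\frac{\overline{\chi_k'(\gamma)}\pi_k(\gamma)v_k'-v_k'}{\varepsilon_k}
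=c_k(\gamma)-\big(\rho_k(\gamma)\xi_k-\xi_k\big)+\frac{e^{-i\varepsilon_k\theta(\gamma)}-1}{\varepsilon_k}\,\rho_k(\gamma)v_k' .
$$
By (4.4) the right-hand side tends to zero in norm along $\omega$. So $\langle\Delta_{k,\chi_k'}v_k',v_k'\rangle=o(\lambda_k)$ along $\omega$, while $\|v_k'\|\to1$. This contradicts the minimality of $\lambda_k$.

Hence, for large $k$, we have $u^k_\gamma v_k=\chi_k(\gamma)v_ku_\gamma$ for all $\gamma$. It follows that $|v_k|$ commutes with $u$ and that $|v_k^*|$ commutes with $u^k$. By Proposition 3.4, neither $\sigma_u$ nor $\sigma_{u^k}$ has an invariant vector. So $|v_k|\in\mathbb Ce$ and $|v_k^*|\in\mathbb Ce_k$. As $\|v_k\|_2=1=\tau(e)$, we get $|v_k|=e$. Then $v_k$ is a partial isometry, and $|v_k^*|=e_k$. $\square$

## 5. Non-isomorphism of the factors

We now show that a lattice in a space with smaller exponent provides a deformation that Theorem 4.4 forbids. We call an orthogonal representation an $L^r$-representation if its complexification is one.

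The cocycle in the next lemma goes back to Faraut and Harzallah [12], and its decay is known; see [24], [26]. We include the short verification.

**Lemma 5.1.** *Let $\Lambda$ be an infinite discrete subgroup of $\mathrm{Isom}(X')$, where $X'$ is a real or complex hyperbolic space, and let $r>Q(X')$. Then $\Lambda$ has an unbounded cocycle into an orthogonal $L^r$-representation.*

*Proof.* For $x$ in the ball put $B(x)=\bigoplus_{j\ge1}j^{-1/2}x^{\otimes j}$, and use the real part of the inner product. Then, by (2.1),
$$
\langle B(x),B(y)\rangle=-\log|1-\langle x,y\rangle|,\qquad\|B(x)-B(y)\|^2=2\log\cosh d(x,y).
$$
Since $B(o)=0$, the rule $g\cdot B(x)=B(gx)$ defines an affine isometric action on the closed real span of $B(X')$. Its linear part is $\rho(g)B(x)=B(gx)-B(go)$. Its cocycle $b(g)=B(go)$ is unbounded on $\Lambda$.

For fixed $y$, the function $z\mapsto\log|1-\langle z,y\rangle|$ is Lipschitz on the ball for the Euclidean distance. Hence $|\langle\rho(g)B(x),B(y)\rangle|\le C_y|gx-go|$. Using (2.1) again,
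$$
|gx-go|^2\le2|1-\langle gx,go\rangle|=\frac{2\cosh d(x,o)}{\cosh d(o,gx)\cosh d(o,go)}\le C_xe^{-2d(o,go)} .
$$
So these matrix elements are $O(e^{-d(o,go)})$. By discreteness, only $O(e^{Q(X')t})$ elements $\lambda\in\Lambda$ satisfy $d(o,\lambda o)\le t$. The matrix elements therefore lie in $\ell^r(\Lambda)$. $\square$

**Proposition 5.2.** *Let $\Gamma$ be a lattice without reflections in $\mathrm{Isom}(X)$, with $Q=Q(X)>2$. Let $\Lambda$ be a countable ICC group with an unbounded cocycle $b$ into an orthogonal $L^r$-representation $\rho$, where $r<Q$. Then $L\Gamma$ and $L\Lambda$ are not stably isomorphic.*

*Proof.* We may assume $r\ge2$. Fix $p$ with $\max(r,Q/2)<p<Q$.

We recall the Gaussian construction [21], [26]. There is a probability measure preserving action of $\Lambda$ on a space $Y$ carrying centred Gaussian variables $W(\xi)$. They depend linearly on $\xi\in\mathcal H_\rho$, have variance $\|\xi\|^2$, and are permuted according to $\rho$. The Koopman representation $\kappa$ on $L^2(Y)\ominus\mathbb C$ is the sum of the positive symmetric powers of $\rho_{\mathbb C}$. It is an $L^r$-representation; let $\mathcal D$ be a dense subspace as in the definition.

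Write $V_\lambda$ for the canonical unitaries of $L^\infty(Y)\rtimes\Lambda$. The formulas
$$
\beta_t|_{L^\infty(Y)}=\mathrm{id},\qquad\beta_t(V_\lambda)=e^{itW(b(\lambda))}V_\lambda
$$
define trace preserving automorphisms, and $\beta_t\to\mathrm{id}$ pointwise in $\|\cdot\|_2$ as $t\to0$. Put
$$
P=M_d(\mathbb C)\otimes L\Lambda\ \subset\ N=M_d(\mathbb C)\otimes\big(L^\infty(Y)\rtimes\Lambda\big),
$$
and let $\beta_t$ act trivially on $M_d(\mathbb C)$. Then
$$
\operatorname{dist}\big(\beta_t(V_\lambda),L^2(P)\big)^2=\tau(1)\big(1-e^{-t^2\|b(\lambda)\|^2}\big).\tag{5.1}
$$

Suppose that $L\Gamma\cong ePe$ for some $d$ and some projection $e\in P$. Normalise $\tau(e)=1$, and let $u_\gamma\in ePe$ be the images of the canonical unitaries. They form an orthonormal family in $L^2(P)$.

We claim that $\sigma_u$ is $p$-tempered. It is the direct sum of the conjugation representations on
$$
\ell^2(\Gamma\setminus\{1\})\qquad\text{and}\qquad e\big(L^2(N)\ominus L^2(P)\big)e .
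$$
The first is $p$-tempered by Lemma 3.3. In the second, the vectors $e\xi ae$ with $\xi\in\mathcal D$ and $a\in P$ span a dense subspace.

For $\xi,\xi'\in\mathcal D$, let $M$ be the operator on $L^2(P)$ that multiplies $M_d(\mathbb C)\otimes V_\lambda$ by $\langle\kappa(\lambda)\xi,\xi'\rangle$. It belongs to the Schatten class $S_r$. For $a,a',x,y\in P$ we have
$$
\langle x\xi ay^*,\xi'a'\rangle=\langle a'^*M(x)a,y\rangle .
$$
This is immediate for $x\in M_d(\mathbb C)\otimes V_\lambda$, and it extends to all $x$ by linearity and normality. Taking $x=y=u_\gamma$ gives
$$
\langle u_\gamma(e\xi ae)u_\gamma^*,\,e\xi'a'e\rangle=\langle Au_\gamma,u_\gamma\rangle,\tag{5.2}
$$
where $A:x\mapsto a'^*M(x)a$ belongs to $S_r$. The diagonal entries of such an operator along an orthonormal family lie in $\ell^r$. So the second summand is an $L^r$-representation of $\Gamma$, and Lemma 3.3 proves the claim.

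Put $u^k=\beta_{1/k}\circ u$. Each $\sigma_{u^k}$ is equivalent to $\sigma_u$, so (4.1) holds. Theorem 4.4 gives, for large $k$,
$$
\beta_{1/k}(ePe)=v_k(ePe)v_k^*,\qquad\|v_k-e\|_2\to0 .
$$
Hence $\operatorname{dist}(\beta_{1/k}(x),L^2(P))\le2\|v_k-e\|_2$ for every contraction $x\in ePe$.

Since $P$ is a II$_1$ factor, it contains partial isometries $z_1,\dots,z_m$ with $z_i^*z_i\le e$ and $\sum_iz_iz_i^*=1$. Any contraction $x\in P$ can be written as $x=\sum_{i,j}z_i(z_i^*xz_j)z_j^*$, with $z_i^*xz_j\in ePe$. Therefore
$$
\sup_{x\in P,\ \|x\|\le1}\operatorname{dist}\big(\beta_{1/k}(x),L^2(P)\big)\le2m^2\Big(\|v_k-e\|_2+\max_i\|\beta_{1/k}(z_i)-z_i\|_2\Big)\longrightarrow0 .
$$
But $b$ is unbounded, so by (5.1) this supremum is at least $\tau(1)^{1/2}$ for every $k$. This is a contradiction. $\square$

Combining Lemma 5.1 and Proposition 5.2, with $\max(2,Q(X'))<r<Q(X)$, we obtain the main result.

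**Theorem 5.3.** *Let $X$ and $X'$ be real or complex hyperbolic spaces with $Q(X)>\max(2,Q(X'))$. Let $\Gamma$ be a lattice without reflections in $\mathrm{Isom}(X)$, and let $\Lambda$ be any infinite discrete ICC subgroup of $\mathrm{Isom}(X')$. Then $L\Gamma$ and $L\Lambda$ are not stably isomorphic.*

**Corollary 5.4.** *Suppose that $L\Gamma$ and $L\Lambda$ are stably isomorphic. Then $n=m$ in each of the following cases:*

1. *$\Gamma$ and $\Lambda$ are lattices in $SO_0(n,1)$ and $SO_0(m,1)$, with $n,m\ge3$;*
2. *$\Gamma$ and $\Lambda$ are lattices in $PU(n,1)$ and $PU(m,1)$, with $n,m\ge1$;*
3. *$\Gamma$ and $\Lambda$ are the fundamental groups of complete real hyperbolic manifolds of finite volume, of dimensions $n,m\ge2$.*

*More generally, (1.2) holds.*

*Proof.* Apply Theorem 5.3, with the roles of the two groups chosen suitably. In case 2, note that $PU(1,1)\cong SO_0(2,1)$. The only pair of distinct exponents that the theorem does not cover is $\{1,2\}$. It occurs only in case 3 and in (1.2), and it is dealt with in Proposition 7.1. $\square$

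**Remark 5.5.** These lattices have no non-trivial amenable normal subgroup, so their reduced $C^*$-algebras have a unique tracial state [3]. An isomorphism of the reduced $C^*$-algebras therefore extends to the factors. Hence the reduced $C^*$-algebra also determines $n$.

## 6. Automorphisms and fundamental group

Theorem 4.4 can also be applied inside $L\Gamma$ itself. It yields an analogue of Connes' theorem [6] for groups with property (T), and the separability arguments below follow that model. A character $\chi\in\widehat\Gamma$ acts on $L\Gamma$ by the automorphism $u_\gamma\mapsto\chi(\gamma)u_\gamma$.

**Theorem 6.1.** *Let $\Gamma$ be a lattice without reflections in $\mathrm{Isom}(H^n_{\mathbb R})$ with $n\ge4$, or in $\mathrm{Isom}(H^n_{\mathbb C})$ with $n\ge2$.*

1. *The subgroup $\mathrm{Inn}(L\Gamma)\cdot\widehat\Gamma$ is open and has countable index in $\mathrm{Aut}(L\Gamma)$. In particular, $\mathrm{Out}(L\Gamma)$ is countable if $\Gamma$ has finite abelianisation.*
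2. *The fundamental group of $L\Gamma$ is countable.*

*Proof.* Put $N=L\Gamma$ and fix $p$ with $\max(2,Q/2)<p<Q$. An isomorphism of $N$ onto a corner of $N$ gives a representation $u$ of $\Gamma$ in $N$. Its $\sigma_u$ is equivalent to the conjugation representation on $\ell^2(\Gamma\setminus\{1\})$. By Lemma 3.3, the second condition in (4.1) thus holds for any sequence of such representations.

The group $\mathrm{Aut}(N)$ is Polish for pointwise $\|\cdot\|_2$-convergence. By Theorem 4.4, every sequence of automorphisms tending to the identity eventually lies in $\mathrm{Inn}(N)\cdot\widehat\Gamma$. So this subgroup is open, and hence has countable index.

Suppose that the fundamental group is uncountable. Then there are uncountably many representations of the above kind whose supports have pairwise distinct traces. They lie in the separable metrisable space $L^2(N)^\Gamma$, so one of them is the limit of a sequence of the others. By Theorem 4.4 the supports are eventually equivalent, which is a contradiction. $\square$

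## 7. The limit cases

The hypothesis $2<p<Q$ has two ends, and we discuss both.

For $X=H^3_{\mathbb R}$ we have $Q=2$, and the range of $p$ is empty. The comparison with surfaces, which was needed in Corollary 5.4, is already contained in the literature on free entropy.

**Proposition 7.1.** *Let $\Gamma$ and $\Lambda$ be torsion-free lattices in $\mathrm{Isom}(H^3_{\mathbb R})$ and $\mathrm{Isom}(H^2_{\mathbb R})$. Then $L\Gamma$ and $L\Lambda$ are not stably isomorphic.*

*Proof.* The group $\Gamma$ is finitely presented and residually finite, and its first $L^2$-Betti number vanishes. So $L\Gamma$ is strongly 1-bounded [25], and so are its amplifications [15]. The group $\Lambda$ is a non-abelian free group or a closed surface group. In the second case it is an amalgam of free groups over $\mathbb Z$. In both cases $L\Lambda$ has a finite generating set of microstates free entropy dimension greater than $1$, by [27] and [4]. By Jung's theorem [17], $L\Lambda$ is not strongly 1-bounded. $\square$

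At the other end, the bound $Q$ in Proposition 5.2 cannot be raised. Indeed, by Lemma 5.1 the group $\Gamma$ itself has an unbounded cocycle into an $L^r$-representation for every $r>Q$.

**Remark 7.2.** Three questions are not decided by the argument.

- The spaces $H^{2n+1}_{\mathbb R}$ and $H^n_{\mathbb C}$ have the same exponent, and we do not separate the factors of their lattices.
- If $\Gamma$ contains reflections, the proof of Lemma 3.3 gives only $p>Q$, which is of no use.
- We do not exclude embeddings $L\Gamma\subset L\Lambda$ when $Q(X)>Q(X')$. For a general embedding we have no control over the conjugation representation of $\Gamma$ on $L^2(L\Lambda)$.

## Appendix

Here we supply the estimates that were used in sections 2 and 3.

*Proof of Lemma 2.1.* The $L^1$-norm of $\psi*\delta_h*\varphi$ is at most $\|\psi\|_1\|\varphi\|_1$. By interpolation it suffices to bound its supremum by $Ce^{-Q|h|}$.

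Choose $R$ such that $B=\{g:|g|\le R\}$ contains $(\operatorname{supp}\psi)^{-1}\operatorname{supp}\psi$ and $\operatorname{supp}\varphi\,(\operatorname{supp}\varphi)^{-1}$. We have
$$
(\psi*\delta_h*\varphi)(x)=\int\psi(g)\varphi(h^{-1}g^{-1}x)\,dg .
$$
If the integrand is non-zero at both $g$ and $g'$, then $g^{-1}g'\in B_h=B\cap hBh^{-1}$. So the supremum is at most $\|\psi\|_\infty\|\varphi\|_\infty\operatorname{vol}(B_h)$.

Elements of $B_h$ move $y=ho$ by at most $R$. On the sphere of radius $|h|$ about $o$, choose a maximal set $y_1,\dots,y_m$ with mutual distances greater than $2R$. The balls of radius $2R+1$ about these points cover the shell between radii $|h|$ and $|h|+1$. Hence $m\ge ce^{Q|h|}$, with $c>0$ depending only on $R$ and $X$.

Take $k_i\in G$ fixing $o$ with $k_iy=y_i$. The sets $k_iB_h$ lie in $B$. They are disjoint, because an element of $k_iB_h$ sends $y$ to within $R$ of $y_i$. Thus $m\operatorname{vol}(B_h)\le\operatorname{vol}(B)$, which is the required bound. $\square$

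*Matrix elements of induced representations.* Let $Z$ be a discrete subgroup of $G$ and $\sigma$ a unitary representation of $Z$. Realise the induced representation $\Pi$ on functions with $F(xz)=\sigma(z)^{-1}F(x)$. The functions
$$
F_{\varphi,\xi}(x)=\sum_{z\in Z}\varphi(xz)\sigma(z)\xi,
$$
with $\varphi\in C_c(G)$ and $\xi$ in a dense subspace, span a dense subspace. Unfolding the integral gives
$$
\langle\Pi(g)F_{\varphi,\xi},F_{\psi,\eta}\rangle=\sum_{z\in Z}\langle\sigma(z)\xi,\eta\rangle K(g,z),\qquad K(g,z)=\int\varphi(g^{-1}xz)\overline{\psi(x)}\,dx .\tag{A.1}
$$
Since $Z$ is discrete, $\sum_z|K(g,z)|$ is bounded uniformly in $g$. Also $\int|K(g,z)|\,dg\le\|\varphi\|_1\|\psi\|_1$. By the Schur test, the kernel $K$ maps $\ell^r(Z)$ into $L^r(G)$. So an $L^r$-representation of $Z$ induces an $L^r$-representation of $G$, as was used in the first part of Lemma 3.3.

For the second part, let $Z$ centralise an isometry $\gamma\ne1$ that has a fixed point and is not a reflection. The fixed set of $\gamma$ is a proper totally geodesic subspace preserved by $Z$. In $H^n_{\mathbb R}$ it has dimension at most $n-2$. In $H^n_{\mathbb C}$ it is a point, a complex subspace of complex dimension at most $n-1$, or a totally real subspace of dimension at most $n$. Since $Q\ge3$, in all cases its balls of radius $t$ have volume $O(e^{(Q-2)t})$. Consequently
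$$
\#\{z\in Z:|z|\le t\}=O(e^{(Q-2)t}).\tag{A.2}
$$

Now $K(\cdot,z)=\overline\psi*\delta_z*\check\varphi$, where $\check\varphi(x)=\varphi(x^{-1})$. By Lemma 2.1 this function is $O(e^{-Q|z|})$. It vanishes at $g$ unless $\big||g|-|z|\big|$ is at most a constant depending on $\varphi$ and $\psi$. Taking $\sigma$ trivial in (A.1) and using (A.2), we find that the matrix elements are $O(e^{-2|g|})$. They lie in $L^r(G)$ for $r>Q/2$, so $L^2(G/Z)$ is an $L^r$-representation for these $r$.

## References

1. B. Bekka, P. de la Harpe and A. Valette, *Kazhdan's Property (T)*, Cambridge University Press, 2008.
2. M. Borst, M. Caspers, M. Klisse and M. Wasilewski, *On the isomorphism class of $q$-Gaussian $C^*$-algebras for infinite variables*, arXiv:2202.13640.
3. E. Breuillard, M. Kalantar, M. Kennedy and N. Ozawa, *$C^*$-simplicity and the unique trace property for discrete groups*, Publ. Math. IHÉS **126** (2017).
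4. N. Brown, K. Dykema and K. Jung, *Free entropy dimension in amalgamated free products*, Proc. London Math. Soc. **97** (2008).
5. M. Caspers, *On the isomorphism class of $q$-Gaussian $W^*$-algebras for infinite variables*, arXiv:2210.11128.
6. A. Connes, *A factor of type II$_1$ with countable fundamental group*, J. Operator Theory **4** (1980).
7. A. Connes and M. Khalkhali, *Spectral Frontiers*, arXiv:2612.00194.
8. M. Cowling, *The Kunze–Stein phenomenon*, Ann. of Math. **107** (1978).
9. M. Cowling and U. Haagerup, *Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one*, Invent. Math. **96** (1989).
10. M. Cowling, U. Haagerup and R. Howe, *Almost $L^2$ matrix coefficients*, J. Reine Angew. Math. **387** (1988).
11. C. Ding and Z. Yang, *Non-isomorphism of $q$-Gaussian von Neumann algebras in infinite variables*, arXiv:2609.07052.
12. J. Faraut and K. Harzallah, *Distances hilbertiennes invariantes sur un espace homogène*, Ann. Inst. Fourier **24** (1974).
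13. D. Fisher and G. Margulis, *Almost isometric actions, property (T), and local rigidity*, Invent. Math. **162** (2005).
14. P.G.A. Floris and H.T. Koelink, *A commuting $q$-analogue of the addition formula for disk polynomials*, Report W95-07, University of Leiden, 1995.
15. B. Hayes, D. Jekel and S. Kunnawalkam Elayavalli, *Property (T) and strong 1-boundedness for von Neumann algebras*, preprint, 2021.
16. C. Herz, *Sur le phénomène de Kunze–Stein*, C. R. Acad. Sci. Paris **271** (1970).
17. K. Jung, *Strongly 1-bounded von Neumann algebras*, Geom. Funct. Anal. **17** (2007).
18. OpenAI, *An isomorphism of the free group factors*, preprint, 2026, github.com/openai/math.
19. P. Pansu, *Cohomologie $L^p$ des variétés à courbure négative, cas du degré 1*, Rend. Sem. Mat. Univ. Politec. Torino, special issue (1989).
20. J. Peterson, *$L^2$-rigidity in von Neumann algebras*, Invent. Math. **175** (2009).
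21. J. Peterson and T. Sinclair, *On cocycle superrigidity for Gaussian actions*, Ergodic Theory Dynam. Systems **32** (2012).
22. S. Popa, *Deformation and rigidity for group actions and von Neumann algebras*, Proc. ICM Madrid 2006, Vol. I.
23. Y. Raynaud and Q. Xu, *On subspaces of non-commutative $L_p$-spaces*, J. Funct. Anal. **203** (2003).
24. Y. Shalom, *Rigidity, unitary representations of semisimple groups, and fundamental groups of manifolds with rank one transformation group*, Ann. of Math. **152** (2000).
25. D. Shlyakhtenko, *Von Neumann algebras of sofic groups with $\beta_1^{(2)}=0$ are strongly 1-bounded*, J. Operator Theory **85** (2021).
26. T. Sinclair, *Strong solidity of group factors from lattices in $SO(n,1)$ and $SU(n,1)$*, J. Funct. Anal. **260** (2011).
27. D. Voiculescu, *The analogues of entropy and of Fisher's information measure in free probability theory, II*, Invent. Math. **118** (1994).
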